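\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}{Convention}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\EE}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\aj}{\operatorname{aj}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\HT}{\operatorname{HT}}
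\newcommand{\vir}{\mathrm{vir}}

\title[Relative Gromov--Witten classes and holomorphic forms]{Higher genus relative Gromov--Witten classes, cyclic covers and holomorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a congruence for absolute and relative Gromov--Witten classes in all positive genera, by localizing on maps from cyclic covers of the source curve. We deduce that, for an arbitrary target, these classes are orthogonal to infinitely many holomorphic forms on the moduli spaces of curves of each genus. This confirms part of the Levine--Pandharipande conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Gromov--Witten theory attaches to a smooth projective variety $X$ a system of cohomology classes on the spaces $\bM_{g,n}$. Fan--Wu--You \cite{FWY} constructed such a system for a smooth pair $(X,D)$, with contact orders of either sign, and asked for the structures that it carries. Much of the recent progress concerns the Virasoro constraints: relative operators are constructed in \cite{GWY}, and a proof of the absolute conjecture is announced in \cite{Vir}. These constraints only involve the pairings of Gromov--Witten classes with tautological classes.

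The rest of the cohomology of $\bM_{g,n}$ is the subject of a conjecture of Levine--Pandharipande \cite{LP}, which says that all Gromov--Witten classes are tautological. It is known for targets with semisimple quantum cohomology \cite{Tel}, for curves \cite{Jan}, for complete intersections \cite{ABPZ}, and for varieties with suitable degenerations \cite{MR}. All these proofs compute the classes using special properties of the target. The axioms of a cohomological field theory do not imply the conjecture \cite{PZ}.

This paper gives a constraint that holds for every target. Theorem \ref{thm:cong} is a congruence satisfied by Gromov--Witten classes modulo all large primes. Theorem \ref{thm:forms} turns it into a vanishing theorem in rational cohomology.

\subsection{Holomorphic forms}

Tautological classes have Hodge type $(d,d)$. The conjecture therefore predicts that Gromov--Witten classes pair to zero with all holomorphic forms of positive degree. Such forms come from elliptic cusp forms in genus one and from Siegel cusp forms in genus two (see \cite{FP,CLPW}). Our main result is the following.
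\begin{quote}
Let $g\geq 2$, and let $\omega$ be a holomorphic form of top degree on $\bM_{g,n}$ which is alternating in $k$ of the markings. If $2k>3g-3+n+m$, then $\omega$ pairs to zero with every absolute or relative Gromov--Witten class that has at most $m$ odd insertions.
\end{quote}
The target, the curve class and the contact orders are arbitrary. We allow descendants, and any number of further markings that are forgotten. For each $g$ and $m$, the statement covers infinitely many forms (Example \ref{ex:higher}). In genus two it covers all Siegel cusp forms of weight $\Sym^j\otimes\det^b$ with $j>m+3$ and $b\geq 3$.

We do not prove the conjecture itself. The theorem says nothing about forms of balanced weight, such as Igusa's form $\chi_{10}$, or about non-tautological algebraic classes. The bound on odd insertions is also needed in our proof (see Remark \ref{rmk:odd}).

\subsection{Cyclic covers}

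Faber--Pandharipande \cite{FP} showed that the representations of $S_n$ in the tautological cohomology of degree $q$ have at most $q/2+1$ rows. Our congruence is a version modulo $p$ of this bound for Gromov--Witten classes.

To prove it, we take a $\Z/p$-cover of the source curve, and consider maps from the cover with each marking replaced by $p$ markings. The original moduli space reappears in the fixed locus of the deck group. The dimension of the new virtual class grows linearly in $p$. On the other hand, adding up each set of $p$ markings gives an invariant map to an abelian scheme whose dimension does not depend on $p$. The pushforward thus vanishes, and localization gives the congruence.

Several ingredients are borrowed. Inserting $p$th powers of classes along an orbit of $\Z/p$ is the idea behind quantum Steenrod operations \cite{Fuk,SW}. Our localization formula is an analogue of \cite{GP}, and its proof follows Chang--Kiem--Li \cite{CKL}. Contracting a symmetric power with a vector that is invariant modulo $p$ is a device of Ash--Stevens \cite{AS}. To return to characteristic zero, we use $p$-adic Hodge theory to show that holomorphic forms force certain classes to be nonzero modulo $p$. This idea is due to Bloch--Esnault \cite{BE} and Farb--Kisin--Wolfson \cite{FKW}.

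\section{Relative and orbifold Gromov--Witten classes}

In this section, we fix the classes to which our results apply and recall the homology theory used in the proofs. Varieties are complex unless we say otherwise.

\subsection{Orbifold theory of root stacks}

Let $X$ be a smooth projective variety, $D$ a smooth divisor, and $\cX=X_{D,r}$ the $r$th root stack. The case $r=1$ is $X$ itself. A topological type $\Gamma$ consists of a genus $g$, a curve class $\beta$, and $\nu$ markings, each with a prescribed sector of $\cX$. Let $\bM_\Gamma(\cX)$ be the stack of twisted stable maps of this type \cite{AGV}.

Write $X_i$ for the coarse space of the $i$th sector, which is $X$ or $D$. The image of the $i$th marking and the cotangent line of the coarse curve give a map
\[
\ev_i:\bM_\Gamma(\cX)\to X_i\times B\Gm .
\]
An \emph{insertion} is a class $\gamma_i=\alpha_i\bar\psi^{b_i}\in H^{e_i}(X_i\times B\Gm,\Q)$. It is \emph{odd} if $e_i$ is odd. For $n\leq\nu$ with $2g-2+n>0$, let $\rho:\bM_\Gamma(\cX)\to\bM_{g,n}$ be the map that remembers the first $n$ markings. We set
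\begin{equation}\label{eqn:class}
\Omega=\rho_*\Big(\prod_{i=1}^{\nu}\ev_i^*\gamma_i\cap[\bM_\Gamma(\cX)]^{\vir}\Big)\in H^*(\bM_{g,n},\Q).
\end{equation}

\subsection{Relative theory}

Now prescribe contact orders $\mu_i\in\Z$ along $D$, of which $\rho_-$ are negative. They determine the sectors of $X_{D,r}$ with ages $\mu_i/r$ modulo $1$. Push the virtual class forward to $\bM_{g,\nu}(X,\beta)\times_{X^\nu}\prod X_i$ and multiply it by $r^{\rho_-}$. By \cite[Theorem 3.1]{FWY}, the result is a polynomial in $r$ for large $r$. Its constant term is the relative Gromov--Witten cycle. For $\rho_-=0$ this is the pushforward of the virtual class of relative stable maps.

\begin{defn}
A \emph{Gromov--Witten class} is a class of the form \eqref{eqn:class}, or the class defined in the same way from a relative Gromov--Witten cycle.
\end{defn}

By Lagrange interpolation, a relative class is a rational linear combination of finitely many classes \eqref{eqn:class} with the same insertions. Our statements are linear and allow finitely many primes to be discarded. It therefore suffices to prove them for root stacks.

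\subsection{Homology with finite coefficients}

The moduli stacks below are separated Deligne--Mumford quotient stacks with quasi-projective coarse spaces \cite{AGOT}. In particular they have the resolution property. Their virtual classes lie in the integral Chow groups of \cite{EG,Kr}, which map to Borel--Moore homology. We write $|S|$ for the coarse space of $S$.

\begin{conv}
Let $p$ be an odd prime and $P=\Z/p$. The symbols $A_*$ and $H_*$ denote Chow groups and Borel--Moore homology with coefficients in $\Fp$. A stack is \emph{$p$-tame} if its stabilizers have order prime to $p$. If $P$ acts on $S$, we write $S_P=[S/P]$. We let $u\in H^2(BP,\Fp)$ be the Chern class of a faithful character.
\end{conv}

A proper morphism with $p$-tame fibers has a pushforward on Borel--Moore homology with coefficients in $\Z_{(p)}$ or $\Fp$. It is functorial, satisfies the projection formula, and is compatible with restriction to open substacks and with change of coefficients. We also have $H_*(S\times BP)=H_*(S)\otimes H^*(BP,\Fp)$, and multiplication by $u$ is injective on this group.

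\section{A congruence in all positive genera}\label{sec:cong}

\subsection{Statement of the congruence}

Let $g\geq1$ and $n=l+k$, where $2g-2+l>0$. Fix a smooth connected variety $B_0$ with a map to $\mathcal M_{g,l}$. Let $\cC_0\to B_0$ be the family of curves, and suppose that it has a section $s$. The smooth variety $\bM_{g,n}\times_{\bM_{g,l}}B_0$ has a proper birational map to the fiber power $\cC_0^k$. Pulling back and pushing forward takes $\Omega\in H^q(\bM_{g,n},\Q)$ to a class
\[
\Omega_{B_0}\in H^q(\cC_0^k,\Q).
\]
It has a well-defined reduction modulo every sufficiently large prime.

\begin{defn}
A \emph{cyclic datum at $p$} is a finite \'etale map $B\to B_0$ together with a surjection of local systems
\[
\widetilde\chi:H_1(\cC/B,\Z)\to\Z/p^2,\qquad \cC=\cC_0\times_{B_0}B.
\]
We denote by $\chi\in H^1(\cC,\Fp)$ the class that vanishes along $s$ and restricts to $\widetilde\chi \bmod p$ on the fibers.
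\end{defn}

Let $\pi:\cC^k\to B$ be the projection, $\chi_i$ the pullback of $\chi$ from the $i$th factor, and $\Omega_B$ the pullback of $\Omega_{B_0}$.

\begin{thm}\label{thm:cong}
Let $\Omega\in H^q(\bM_{g,l+k},\Q)$ be a Gromov--Witten class with at most $m$ odd insertions. Suppose that $2k>q+m$. Then for every sufficiently large prime $p$ and every cyclic datum at $p$,
\[
\pi_*(\chi_1\cdots\chi_k\cdot\Omega_B)=0\quad\text{in } H^{q-k}(B,\Fp).
\]
\end{thm}

The classes $\chi_i$ anticommute, so the theorem concerns the part of $\Omega$ that is alternating in the last $k$ markings. The proof is completed in Section \ref{sec:proof}. The rest of this section sets up the geometry.

\subsection{Maps from the cover}

Fix a very ample divisor $H$ on $X$ and put $w=H\cdot\beta+\nu$. We may assume that the insertions are integral. We take $p>\max(w,r)$ such that $H_2(X,\Z)$ has no $p$-torsion. Let
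\[
F=\bM_\Gamma(\cX)\times_{\bM_{g,l}}B,
\]
and let $v$ be its virtual dimension relative to $B$. A point of $F$ over $b$ is a stable map whose source $\Sigma$ has a contraction to $C_b$. The positive-dimensional fibers of the contraction are trees of rational curves, which we call \emph{tails}.

Let $J\to B$ be the Jacobian and $\aj:\cC\to J$ the Abel--Jacobi map given by $s$. The character $\widetilde\chi\bmod p$ defines an isogeny $\widetilde J\to J$ with kernel $P$. Set $\widetilde\cC=\cC\times_J\widetilde J$. This is a family of connected \'etale $P$-covers of $\cC$.

\begin{defn}
Let $Y\to B$ be the stack of twisted stable maps $\widetilde\Sigma\to\cX$ of genus $p(g-1)+1$ and class $p\beta$, together with a contraction $\widetilde\Sigma\to\widetilde C_b$. The markings come in $\nu$ \emph{blocks} of size $p$, and those of the $i$th block lie in the $i$th sector of $\Gamma$. We impose the following conditions.
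\begin{enumerate}
\item For $i\leq l$, the $i$th block has one marking over each of the $p$ preimages in $\widetilde C_b$ of the $i$th marked point of $C_b$.
\item For $i>l$, the markings of the $i$th block are labeled by $\Z/p$ up to a cyclic shift. We call these blocks \emph{free}.
\end{enumerate}
The group $P$ acts on $Y$ by composing the contraction with deck transformations.
\end{defn}

The stack $Y$ is proper over $B$. If $\widetilde\Gamma$ is the topological type just described and $\widetilde g$ is its genus, then
\[
Y_P=[\bM_{\widetilde\Gamma}(\cX)/(\Z/p)^\nu]\times_{[\bM_{\widetilde g,pl}/(\Z/p)^l]}(B\times BP).
\]
We give $F$ and $Y_P$ the perfect obstruction theories that come from the corresponding derived fiber products \cite{STV}.

For $l<i\leq l+k$, add up the images in $\widetilde J$ of the markings of the $i$th block. This defines a proper map
\[
\sigma:Y\to\widetilde J^k .
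\]
A deck transformation $t\in P\subset\widetilde J$ changes each sum by $pt=0$. Hence $\sigma$ is $P$-invariant.

\subsection{Heavy tails}

The stack $Y$ need not be $p$-tame. We show that this is harmless, up to a power of $u$ that does not depend on $p$.

For a point of $Y$ and $x\in\widetilde C_b$, let $\wt(x)$ be the $H$-degree of the fiber over $x$ plus the number of markings on it. The weights add up to at most $pw$. Consider the divisor
\[
E=\sum_{x}\lfloor\wt(x)/p\rfloor\,x,\qquad \deg E\leq w.
\]
Under specialization, the weight of $x$ is at least the sum of the weights of the points that tend to $x$. So the special divisor $E$ contains the limit of the general one. It follows that $\deg E$ is upper semicontinuous, and that $E$ varies continuously where its degree is constant. Let $T\subset Y$ be the closed substack where $E\neq0$, and let $U=Y\setminus T$.

\begin{lem}\label{lem:heavy}
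\leavevmode
\begin{enumerate}
\item The stacks $U$ and $F$ are $p$-tame.
\item Let $a=w(\dim B+w+1)$. Then $u^a$ annihilates $H_*(|T|_P)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a point of $U$ has an automorphism of order $p$. It preserves each fiber of the contraction. If it shifted a free block, then the $p$ markings of that block would lie in one fiber, which is excluded on $U$. So it fixes all markings.

A tail has fewer than $p$ components of positive degree, so each of them is preserved. By stability, every end of a tail has positive degree or carries a marking. Hence all components and nodes are preserved. A component of positive degree less than $p$ has no automorphism of order $p$ over $X$, and a tail component of degree zero has at least three special points. The automorphism is therefore trivial on the coarse curve. Its order then divides a power of $r$, a contradiction. The same argument applies to $F$, where all weights are at most $w$.

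For (2), let $T_h\subset|T|$ be the stratum where $\deg E=h$, with $1\leq h\leq w<p$. The divisor $E$ gives a continuous equivariant map $T_h\to\Sym^h_B\widetilde\cC$. The action of $P$ on the target is free, since an invariant divisor has degree divisible by $p$. The quotient has complex dimension at most $\dim B+w$. Thus $u^{\dim B+w+1}=0$ on $(T_h)_P$. There are at most $w$ strata, and the long exact sequences give the claim.
\end{proof}

\subsection{The fixed locus}

Let $Y^P$ be the homotopy fixed stack. Its objects are those of $Y$ together with a lift of the $P$-action on $\widetilde C_b$ to the stable map. Let $\iota:Y^P\times BP\to Y_P$ be the natural map.

\begin{lem}\label{lem:fixed}
\leavevmode
\begin{enumerate}
\item The stack $Y^P$ is a disjoint union of copies of $F$, indexed by the tuples $(a_i)_{i>l}\in(\Fp^*)^{\nu-l}$. It maps into $U$.
\item On each copy, the invariant part of the obstruction theory of $Y$ is the obstruction theory of $F$. Every nontrivial character of $P$ occurs with virtual rank $v$.
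\item Let $\varphi:J\to\widetilde J$ be the isogeny induced by multiplication by $p$ on $\widetilde J$. On each copy, $\sigma$ is the composition of $F\to\cC^k$ with $(\varphi\circ\aj)^k$.
\end{enumerate}
\end{lem}

\begin{proof}
A lifted action is free on $\widetilde\Sigma$, because the action on $\widetilde C_b$ is free. In particular, the generator of $P$ shifts each free block by some $a_i\neq0$, and each block is one orbit. By \'etale descent, $\Sigma=\widetilde\Sigma/P$ carries a stable map with a contraction to $C_b$. Its class is $\beta$ since $H_2(X,\Z)$ has no $p$-torsion. Conversely, a point of $F$ and a tuple $(a_i)$ determine the fixed point $\widetilde\Sigma=\Sigma\times_{C_b}\widetilde C_b$. These constructions work in families and are inverse to each other. All weights of $\widetilde\Sigma$ are at most $w<p$. This proves (1).

Pulling back along the cover is a morphism of derived moduli stacks. It therefore induces a map of obstruction theories which is compatible with the cotangent complexes. The tangent complex of $F$ over $B$ is built by exact triangles from
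\[
R\Gamma(\Sigma,f^*T_\cX),\quad R\mathrm{Hom}\big(\Omega_\Sigma({\textstyle\sum_{i\leq\nu}x_i}),\sO_\Sigma\big),\quad R\Gamma\big(C_b,T_{C_b}(-{\textstyle\sum_{i\leq l}x_i})\big).
\]
The tangent complex of $Y$ over $B$ is built in the same way from the pullbacks to the covers. The pushforward of $\sO_{\widetilde C_b}$ is a sum $\bigoplus_{j\in\Z/p}L^j$ of eigenbundles of degree zero. So the part of weight $j$ is obtained by twisting the three complexes by $L^j$. For $j=0$ nothing changes. For any $j$, the virtual rank is $v$ by Riemann--Roch.

Finally, the orbit of $y\in\widetilde J$ has sum $py+\sum_{t\in P}t=py$, as $p$ is odd. This gives (3).
\end{proof}

\section{Localization modulo \texorpdfstring{$p$}{p}}

In this section, we prove a virtual localization formula for $P$ and use it to deduce Theorem \ref{thm:cong}. We first state the formula.

Write $\cF=Y^P\times BP$. Present the moving part of the virtual tangent complex on $\cF$ as a complex of vector bundles $N=[N_0\to N_1]$ with no invariant summand. The Euler classes $e(N_0)$ and $e(N_1)$ become invertible in cohomology once $u$ is inverted. Indeed, $F$ is $p$-tame, so its cohomology of positive degree is nilpotent.

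\begin{prop}\label{prop:loc}
In $H_*(U_P)[u^{-1}]$ we have
\[
[U_P]^{\vir}=\iota_*\Big(\frac{e(N_1)}{e(N_0)}\cap[\cF]^{\vir}\Big).
\]
\end{prop}

\subsection{Proof of the localization formula}

We follow \cite{CKL}. Some care is needed because $\iota$ is finite and unramified but need not be a closed immersion.

\subsubsection*{Step $1$, stabilizers.}
Let $G$ be a stabilizer of $U_P$. The kernel of $G\to P$ has order prime to $p$. So $G$ has no subgroup of order $p^2$, and each subgroup of order $p$ maps isomorphically to $P$. The stack $\cF$ is the open and closed part of the inertia stack of $U_P$ consisting of the elements of order $p$ that map to the generator of $P$. By Sylow's theorem, each nonempty geometric fiber of $\iota$ has cardinality $1$ modulo $p$.

On a $p$-tame stack over $BP$, the line bundle defining $u$ descends to the coarse space. It is then trivial on the strata of some stratification. Hence $u$ acts nilpotently on the Chow groups of such a stack.

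\subsubsection*{Step $2$, concentration.}
The complement of the image of $\iota$ is $p$-tame, so its Chow groups vanish after inverting $u$. Stratify the image so that $\iota$ is finite \'etale over each stratum, with reduced structures. The degrees are prime to $p$, so $\iota_*$ is surjective over each stratum. By the excision sequences,
\[
[U_P]^{\vir}=\iota_*\xi\qquad\text{for some }\xi\in A_*(\cF)[u^{-1}].
\]

\subsubsection*{Step $3$, virtual pullback.}
Let $\mathcal E\to L_{U_P}$ be the obstruction theory, and write $\iota^*\mathcal E=\mathcal E^{\mathrm{fix}}\oplus N^\vee$. The map $\iota^*\mathcal E\to L_\cF$ vanishes on $N^\vee$, because $P$ acts trivially on $L_\cF$. It thus factors through
\[
\mathcal E'=\mathcal E^{\mathrm{fix}}\oplus N_1^\vee[1].
\]
This is a perfect obstruction theory on $\cF$ with virtual class $e(N_1)\cap[\cF]^{\vir}$. The cone of $\iota^*\mathcal E\to\mathcal E'$ is $N_0^\vee[1]$. By the long exact sequences, the induced map $N_0^\vee[1]\to L_\iota$ is a relative obstruction theory. We obtain a compatible triple in the sense of \cite{Man}, and a virtual pullback with
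\[
\iota^![U_P]^{\vir}=e(N_1)\cap[\cF]^{\vir}.
\]

Virtual pullback commutes with projective pushforward \cite{Man}, so $\iota^!\iota_*\xi$ can be computed on $\cF\times_{U_P}\cF$. The diagonal is open and closed there, and it contributes $e(N_0)\cap\xi$. A point off the diagonal is given by two distinct elements of order $p$ in a stabilizer $G$, with the same image in $P$. If an element of order $p$ commuted with both, then both would lie in the subgroup that it generates, and they would coincide. So the complement of the diagonal is $p$-tame, and it contributes zero after inverting $u$. We conclude that
\[
e(N_0)\cap\xi=e(N_1)\cap[\cF]^{\vir}.
\]
Passing to homology and inverting $e(N_0)$ proves Proposition \ref{prop:loc}. \qed

\subsection{Proof of the congruence}\label{sec:proof}

We now prove Theorem \ref{thm:cong}. We may decrease $m$ to the number of odd insertions $\gamma_i$ with $i>l$. Put
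\[
\zeta=\prod_{i=1}^\nu\ev_i^*\gamma_i\cap[F]^{\vir}\in H_*(F).
\]
For large $p$, its pushforward to $\cC^k$ is Poincar\'e dual to $\Omega_B \bmod p$. Comparing degrees gives
\begin{equation}\label{eqn:delta}
2v-\sum_i e_i=2k-q\geq m+1 .
\end{equation}

\subsubsection*{Step $1$, the insertions on the cover.}
Each block is a $\Z/p$-torsor over $Y_P$. Evaluating its markings gives a map
\[
Y_P\to[(X_i\times B\Gm)^p/(\Z/p)].
\]
Let $\mathcal P(\gamma_i)\in H^{pe_i}(Y_P,\Fp)$ be the pullback of Steenrod's external power of $\gamma_i$, and let $u_i\in H^2(Y_P,\Fp)$ be the pullback of $u$ under the classifying map of the torsor. We use the following property \cite[Chapter VII]{SE}. On the diagonal, the external power of a class $\gamma$ of degree $e$ restricts to
\begin{equation}\label{eqn:steenrod}
c_e\,\gamma\,u^{e(p-1)/2}+\cdots,\qquad c_e\in\Fp^*,
\end{equation}
where the omitted terms have degree greater than $e$ on $X_i\times B\Gm$. Define
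\[
\Theta=\prod_{i=1}^\nu\mathcal P(\gamma_i)\prod_{i>l,\ e_i\text{ odd}}u_i^{(p-1)/2}.
\]

By Lemma \ref{lem:heavy}(1), we can push $\Theta\cap[U_P]^{\vir}$ forward to a class $z\in H_d(|U|_P)$. The relative virtual dimension of $Y$ is $pv$. So by \eqref{eqn:delta},
\begin{equation}\label{eqn:degree}
d=2\dim B+p(2k-q)-(p-1)m\geq 2\dim B+p.
\end{equation}

\subsubsection*{Step $2$, vanishing of the pushforward.}
By Lemma \ref{lem:heavy}(2), the boundary of $u^az$ in $H_*(|T|_P)$ is zero. So $u^az$ extends to a class $\bar z\in H_{d-2a}(|Y|_P)$. The map $\sigma$ induces a proper representable map $|Y|_P\to\widetilde J^k\times BP$. The homology of the target vanishes in degrees above $2\dim B+2gk$. Since $a$ does not depend on $p$, we may assume that $p>2a+2gk$. Then \eqref{eqn:degree} gives
\[
\sigma_*\bar z=0.
\]

Consider the class
\[
\eta=\iota^*\Theta\cdot\frac{e(N_1)}{e(N_0)}\cap[\cF]^{\vir}\in H_*(\cF)[u^{-1}].
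\]
The map $\cF\to|Y|_P$ is proper with $p$-tame fibers. By Proposition \ref{prop:loc}, the pushforward of $u^a\eta$ agrees with $\bar z$ on $|U|_P$ after inverting $u$. Since $H_*(|T|_P)[u^{-1}]=0$, the two classes agree on $|Y|_P$. Hence
\begin{equation}\label{eqn:vanish}
\sigma_*\eta=0\quad\text{in }H_*(\widetilde J^k)\otimes H^*(BP,\Fp)[u^{-1}].
\end{equation}

\subsubsection*{Step $3$, the leading term.}
Consider the copy of $F$ indexed by $(a_i)$. The markings of the $i$th block form one orbit, so their evaluation map factors through the diagonal. With a suitable choice of signs, $u_i$ restricts to $a_iu$ plus a class on $F$. For $i\leq l$ the same holds with a nonzero constant in place of $a_i$. By Lemma \ref{lem:fixed}(2),
\[
\frac{e(N_1)}{e(N_0)}=\big((p-1)!\,u^{p-1}\big)^{-v}+\text{terms of positive degree on }F.
\]
Together with \eqref{eqn:steenrod}, this shows that on our copy
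\[
\eta=c\,\zeta\otimes u^{b}+\text{terms of smaller homological degree on }F,
\]
with $c\in\Fp^*$ and $b\in\Z$.

The number $a_i$ enters $c$ through the factor $a_i^{e_i(p-1)/2}$ if $e_i$ is even, and through $a_i^{(e_i+1)(p-1)/2}$ if $e_i$ is odd. Both factors equal $1$. So $c$ is the same on all copies. There are $(p-1)^{\nu-l}$ copies, which is prime to $p$. The part of \eqref{eqn:vanish} of largest homological degree on $\widetilde J^k$ therefore gives
\begin{equation}\label{eqn:push}
\sigma_*\zeta=0\quad\text{in }H_*(\widetilde J^k).
\end{equation}

Let $\Lambda=H_1(J/B,\Z)$. The corresponding lattice for $\widetilde J$ is the kernel of $\widetilde\chi\bmod p$. On it, $\widetilde\chi/p$ is a character with values in $\Fp$. Let $\kappa\in H^1(\widetilde J,\Fp)$ be the class of this character which vanishes along the zero section. The isogeny $\varphi$ acts on lattices as multiplication by $p$, so $\aj^*\varphi^*\kappa=\chi$. Now cap \eqref{eqn:push} with $\kappa_1\cdots\kappa_k$ and push forward to $B$. By Lemma \ref{lem:fixed}(3) and the projection formula, we obtain Theorem \ref{thm:cong}. \qed

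\begin{rmk}\label{rmk:odd}
Without the factor $u_i^{(p-1)/2}$, an odd insertion would weight the copies of $F$ by the Legendre symbol of $a_i$, and their contributions would cancel. This factor is the source of the term $m$ in our bounds. We do not know how to remove it.
\end{rmk}

\section{Holomorphic forms on the moduli space of curves}

In this section, we derive our main vanishing theorem from Theorem \ref{thm:cong}. We write $K$ for canonical bundles and $\EE$ for the Hodge bundle.

\subsection{The vanishing theorem}

\begin{thm}\label{thm:forms}
Let $g\geq1$ and $n=l+k$ with $2g-2+l>0$. Let $\omega\in H^0(\bM_{g,n},K)$ be alternating in the last $k$ markings, and suppose that
\[
2k>3g-3+n+m.
\]
Then $\int_{\bM_{g,n}}\omega\cdot\Omega=0$ for every Gromov--Witten class $\Omega$ with at most $m$ odd insertions.
\end{thm}

For $g\geq2$, forgetting the markings one at a time gives
\[
H^0(\bM_{g,n},K)=H^0(\bM_g,K\otimes\EE^{\otimes n}).
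\]
Here $S_n$ permutes the factors, twisted by the sign character. So alternating forms correspond to symmetric tensors. For a partition $\lambda$ of $n$, we say that a form has \emph{weight} $\lambda$ if it lies in the isotypic part of the Schur functor $\mathbb S_\lambda\EE$. The corresponding representation of $S_n$ has $\lambda_1$ rows, and it is spanned by vectors that are alternating in some $\lambda_1$ markings. We obtain the following.

\begin{cor}\label{cor:weight}
Let $g\geq2$ and $\lambda_1-\lambda_2-\cdots-\lambda_g>3g-3+m$. Then every form of weight $\lambda$ pairs to zero with every Gromov--Witten class that has at most $m$ odd insertions.
\end{cor}

\begin{ex}
A Siegel cusp form of genus two and weight $\Sym^j\otimes\det^b$, with $b\geq3$, gives forms of weight $\lambda=(j+b-3,b-3)$ (see \cite{FP,CLPW}). The corollary applies to them when $j>m+3$.
\end{ex}

\begin{ex}\label{ex:higher}
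Let $g\geq3$. We show that for a suitable fixed $l$ and every $k$, there is a nonzero top form on $\bM_{g,l+k}$ that is alternating in $k$ markings. Theorem \ref{thm:forms} applies to it as soon as $k>3g-3+l+m$.

Choose a generically finite surjection $f:Z\to\bM_g$ from a smooth projective variety. The bundle $f^*\EE$ is nef. By Griffiths vanishing and Castelnuovo--Mumford regularity, there is a line bundle $A$ such that $A\otimes\Sym^kf^*\EE$ is globally generated for all $k$. The line bundle $\det\EE$ is big, and $\bM_g$ has trivial generic stabilizer. So the torsion-free sheaf $f_*A$ embeds in a sum of copies of $K\otimes(\det\EE)^b$ for some $b$. Hence $K\otimes(\det\EE)^b\otimes\Sym^k\EE$ has a nonzero section for all $k$, and we can take $l=gb$.
\end{ex}

The rest of the section proves Theorem \ref{thm:forms}.

\subsection{The Hodge--Tate map}

Let $\sO$ be the ring of integers of $\C_p$, let $\mathfrak m$ be its maximal ideal, and let $\zeta_p$ be a primitive $p$th root of unity. We trivialize Tate twists unless we display them. We need the following results.

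Let $\mathfrak S$ be a smooth $p$-adic formal scheme over $\sO$ with generic fiber $S$. Let $\epsilon$ be the projection from the pro-\'etale site of $S$ to $\mathfrak S$. By \cite[Theorem 8.3 and Lemma 6.4]{BMS}, the quotient of $R^q\epsilon_*\widehat\sO_S^+$ by its $(\zeta_p-1)$-torsion is $\Omega^q_{\mathfrak S/\sO}$. This gives a $\Z_p$-linear map
\[
\HT:H^q(S,\Z_p)\to H^0(\mathfrak S,\Omega^q),
\]
which commutes with pullback by morphisms of smooth formal schemes.

Suppose that $\mathfrak S$ is proper and has torsion-free Hodge cohomology. Then
\begin{equation}\label{eqn:almost}
\sO\cdot\HT\big(H^q(S,\Z_p)\big)\supset\mathfrak m\,(\zeta_p-1)^q\,H^0(\mathfrak S,\Omega^q).
\end{equation}
Indeed, the complex $\widetilde\Omega=L\eta_{\zeta_p-1}R\epsilon_*\widehat\sO_S^+$ has cohomology sheaves $\Omega^i$. Its natural map to $R\epsilon_*\widehat\sO_S^+$ induces multiplication by $(\zeta_p-1)^q$ on $\Omega^q$. Its hypercohomology spectral sequence has torsion-free terms and degenerates after inverting $p$ \cite[Theorem 13.3]{BMS}. Hence $H^q(\mathfrak S,\widetilde\Omega)\to H^0(\mathfrak S,\Omega^q)$ is onto. Finally, $\mathfrak m$ annihilates the cokernel of $H^q(S,\Z_p)\otimes\sO\to H^q(S,\widehat\sO_S^+)$, by the primitive comparison theorem \cite[Theorem 5.1]{Sch}.

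Now let $Z$ be a smooth connected projective variety of dimension $q$. Let $M\subset H^q(Z,\Q)$ be the image of an algebraic correspondence from a smooth projective variety, restricted to a K\"unneth summand if that variety is a product. Choose a finitely generated ring $R\subset\C$ over which these data and an ample class are defined. Enlarge it so that $Z$ has a smooth projective model with free Hodge cohomology.

By \cite{Cas}, there are infinitely many $p$ for which $R$ embeds in $\Z_p$. For such $p$, extend the embedding to an isomorphism $\C\cong\C_p$. We obtain a formal model $\mathfrak Z$ of $Z$ over $\sO$.

\begin{lem}\label{lem:HT}
Suppose that $M^{q,0}\neq0$. If $p$ is as above and sufficiently large, there is an integral class $x\in M$ such that $\HT(x)$ is not divisible by $p$ in $H^0(\mathfrak Z,\Omega^q)$.
\end{lem}

\begin{proof}
Replace $M$ by its intersection with the primitive cohomology, which does not change $M^{q,0}$. By the Hodge--Riemann relations, $H^q(Z,\Q)=M\oplus M^\perp$. For large $p$ this induces a decomposition $H^q(Z,\Z_p)=M_p\oplus M_p^\perp$ of representations of the Galois group of $\Q_p$.

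The $p$-adic de Rham comparison is compatible with algebraic correspondences \cite{Fal}. So the multiplicity of $\C_p(-q)$ in $M_p^\perp\otimes\C_p$ is $h^{q,0}(Z)-\dim M^{q,0}$. This is less than $h^{q,0}(Z)$. Hence the Galois equivariant map
\[
\HT:M_p^\perp\otimes\C_p\to H^0(Z,\Omega^q)(-q)
\]
is not surjective.

Put $L=H^0(\mathfrak Z,\Omega^q)$, and suppose that $\HT(M_p)\subset pL$. If $p>2q+1$, then \eqref{eqn:almost} gives
\[
p^{1/2}L\subset\sO\cdot\HT(M_p^\perp)+pL.
\]
By Nakayama's lemma, $\HT(M_p^\perp)$ then spans $L[1/p]$. This is a contradiction.
\end{proof}

\subsection{From the congruence to the vanishing}

Let $q=3g-3+n$. Suppose that a class \eqref{eqn:class} with at most $m$ odd insertions pairs nontrivially with $\omega$. We derive a contradiction in three steps.

\subsubsection*{Step $1$, choosing a class.}
Let the classes $\alpha_i$ vary, keeping their degrees fixed, and antisymmetrize the resulting classes in the last $k$ markings. They span a Hodge substructure $M\subset H^q(\bM_{g,n},\Q)$. It pairs nontrivially with $\omega$, so $M^{0,q}\neq0$ and hence $M^{q,0}\neq0$.

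Choose a connected affine variety $B_0$, \'etale over $\mathcal M_{g,l}$, over which the curve has a section $s$. Its dimension is $j=q-k$. Let $W=\mathcal M_{g,n}\times_{\mathcal M_{g,l}}B_0$, an open subset of $\cC_0^k$. Let $Z$ be a smooth projective compactification of $W$ that maps to $|\bM_{g,n}|$. We view $M$ inside $H^q(Z,\Q)$. For $x\in M$, the classes $x$ and $x_{B_0}$ agree on $W$.

Enlarge $R$ so that all these objects are defined over it, $B_0$ is \'etale over $\mathcal M_{g,l}$, and $W$ is fiberwise dense in $Z$. A lattice in $M$ is generated by finitely many rational combinations of Gromov--Witten classes. So for large $p$, Theorem \ref{thm:cong} applies to all integral classes of $M$. Fix such a prime and a class $x$ as in Lemma \ref{lem:HT}. Write
\begin{equation}\label{eqn:eta}
\HT(x)=\varpi\,\eta_0,\qquad \varpi\in\sO\setminus p\sO,
\end{equation}
where $\eta_0$ is nonzero on the special fiber of $\mathfrak Z$. That fiber is smooth and connected, so $\eta_0$ is nonzero on each of its nonempty open subsets.

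\subsubsection*{Step $2$, passing to Jacobians.}
Let $V$ be the local system of first cohomology groups of the curves, with coefficients in $\Z_p$. Use $s$ to split the relative cohomology of $\cC_0$. Then $x_{B_0}$ has a component $x_V\in H^j(B_0,V^{\otimes k})$. Each other component is either pulled back along a projection $\cC_0^k\to\cC_0^{k-1}$, or supported where one of the points lies on $s$. The map $\HT$ vanishes on both kinds. For the first kind there are no forms of degree $q$ on $\cC_0^{k-1}$, and the second kind vanishes on a fiberwise dense open subset.

Let $J_0\to B_0$ be the Jacobian. Since $B_0$ is affine of dimension $j$, local systems on it have no cohomology above degree $j$. The Leray spectral sequence therefore gives a functorial map $H^j(B_0,V^{\otimes k})\to H^q(J_0^k,\Z_p)$. Let $y$ be the image of $x_V$. On the formal model of $W$ we have
\[
(\aj^k)^*\HT(y)=\HT(x).
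\]

The direct image of $\Omega^q_{J_0^k}$ on the base has a filtration with quotients
\[
\Omega^i_{B_0}\otimes\textstyle\bigwedge^{d_1}\EE\otimes\cdots\otimes\bigwedge^{d_k}\EE,\qquad i+\sum d_h=q.
\]
Multiplication by $2$ on the $h$th factor acts on this quotient by $2^{d_h}$, and it acts on $y$ by $2$. Hence $\HT(y)$ is a section of the subsheaf $K_{B_0}\otimes\EE^{\otimes k}$. Pullback by $\aj^k$ identifies this subsheaf with the top forms on $\cC_0^k$. Thus $\HT(y)=\varpi\eta_0$, where we now regard $\eta_0$ as a section of $K_{B_0}\otimes\EE^{\otimes k}$. It is a symmetric tensor because $x$ is alternating.

Let $B\to B_0$ parametrize the points $t\in J_0$ of exact order $p^2$. The Weil pairing with $t$ is a cyclic datum. Put $J'=J/\langle pt\rangle$, and let $\phi:J'\to J$ be induced by multiplication by $p$. Modulo $p$, the image of $\phi_*$ on first homology is the line spanned by $pt\in J[p]=H_1(J,\Fp)$. So the map $\phi^*$ on $V/pV$ factors through the pairing with $\chi$,
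\[
\langle\chi,-\rangle:V/pV\to\Fp.
\]
Since $\chi$ vanishes along $s$, we have
\[
\langle\chi^{\otimes k},x_V\rangle=\pm\pi_*(\chi_1\cdots\chi_k\cdot x_B),
\]
and this is zero by Theorem \ref{thm:cong}. We conclude that
\begin{equation}\label{eqn:div}
(\phi^k)^*y\in p\,H^q\big((J')^k,\Z_p\big).
\end{equation}

\subsubsection*{Step $3$, the ordinary locus.}
The generic curve of genus $g$ in characteristic $p$ is ordinary \cite{Kob}. So there is a nonempty connected affine formal scheme $\mathfrak B$, \'etale over the formal model of $B_0$, over which the Jacobian $\mathfrak J$ is ordinary and $\mathfrak J[p^2]^0\cong\mu_{p^2}^g$. This isomorphism gives a basis of $\operatorname{Lie}\mathfrak J$ on the special fiber.

In this basis, the symmetric tensor $\eta_0$ reduces to a homogeneous polynomial of degree $k$ in $g$ variables, with coefficients in $K_{B_0}$. We may assume that $p>k$. Then the polynomial is nonzero, and it cannot vanish at all points of $\Fp^g$. After an integral change of basis, it is nonzero on the first basis vector.

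Let $t$ be a generator of the first factor $\mu_{p^2}$ on the generic fiber of $\mathfrak B$. It defines a map from that generic fiber to $B$. The isogeny $\phi$ extends to $\mathfrak J'=\mathfrak J/\mu_p\to\mathfrak J$. On the formal groups of a geometric special fiber it is given by
\[
(z_1,z_2,\ldots,z_g)\mapsto(z_1,z_2^p,\ldots,z_g^p).
\]
The image of its differential is the line through the first basis vector. Therefore $(\phi^k)^*\eta_0$ is nonzero modulo $\mathfrak m$. By \eqref{eqn:eta}, the form
\[
\HT\big((\phi^k)^*y\big)=\varpi\,(\phi^k)^*\eta_0
\]
is not divisible by $p$. This contradicts \eqref{eqn:div} and proves Theorem \ref{thm:forms}. \qed

\end{document}
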